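\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\allowdisplaybreaks

\begin{document}

\title[Critical parabolic Lane-Emden system]{Type I blow-up for the parabolic Lane-Emden system at the Sobolev exponent in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider non-negative solutions of the parabolic Lane-Emden system
\[
u_t-\Delta u=v^p,\qquad v_t-\Delta v=u^q\qquad\text{in }\mr^n\times(0,T)
\]
at the point $p=q=\frac{n+2}{n-2}$ of the Sobolev hyperbola, where the Liouville property fails. We prove that for every $n\geq3$, every finite time blow-up is of Type~I. In particular, the energy-critical heat equation has no non-negative Type~II blow-up in any dimension. For this equation the result was known for $n\geq7$ and for radial solutions. The proof rests on a nonlinear form of Picone's identity, which produces an entropy that keeps positive bubbles from shrinking.
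\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$ and $p_S=\frac{n+2}{n-2}$. By the theorem of Gidas and Spruck \cite{GS}, the Lane-Emden equation
\begin{equation}\label{leequ}
-\Delta u=u^p,\quad x\in\mr^n,
\end{equation}
has no positive solution for $1<p<p_S$. For $p=p_S$, Caffarelli, Gidas and Spruck \cite{CGS} showed that the positive solutions are exactly the functions
\begin{equation}\label{bubble}
U_{\lambda,\xi}(x)=\lambda^{-\frac{n-2}2}U\Big(\frac{x-\xi}{\lambda}\Big),\qquad
U(z)=\Big(\frac{\sqrt{n(n-2)}}{1+|z|^2}\Big)^{\frac{n-2}2}.
\end{equation}

For the Lane-Emden system $-\Delta u=v^p$, $-\Delta v=u^q$, the role of $p_S$ is played by the Sobolev hyperbola
\begin{equation}\label{hyperbola}
\frac1{p+1}+\frac1{q+1}=1-\frac2n .
\end{equation}
The Lane-Emden conjecture states that there is no positive entire solution below this curve. It was proved for $n=3$ by Pol\'a\v cik, Quittner and Souplet \cite{PQS1}, building on work of Serrin and Zou, and for $n=4$ by Souplet \cite{S}. For $n\geq5$ and $p,q\geq1$, K.~Li, M.~Li and Wei \cite{LLW} came within $4/n^2$ of \eqref{hyperbola} by combining an Obata-type inequality with Picone's identity. The full conjecture has since been proved by OpenAI \cite{OA}, and Mitidieri \cite{Mi} gave a second proof. Guo, Hu, Peng and Yuan \cite{GHPY} classified the positive solutions on \eqref{hyperbola}.

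One of the main uses of such Liouville theorems is the control of singularities. Consider the parabolic system
\begin{equation}\label{parsys}
\begin{cases}
u_t-\Delta u=v^p,& (x,t)\in\mr^n\times(0,T),\\
v_t-\Delta v=u^q,& (x,t)\in\mr^n\times(0,T),
\end{cases}
\end{equation}
with $pq>1$ and $T<\infty$. For $p=q$ and $u=v$ it reduces to
\begin{equation}\label{parequ}
u_t-\Delta u=u^p .
\end{equation}
The scaling exponents of \eqref{parsys} are $\alpha=\frac{2(p+1)}{pq-1}$ and $\beta=\frac{2(q+1)}{pq-1}$. A blow-up at time $T$ is of \emph{Type I} if
\[
\|u(t)\|_\infty\leq C(T-t)^{-\alpha/2},\qquad \|v(t)\|_\infty\leq C(T-t)^{-\beta/2},
\]
and of \emph{Type II} otherwise. For \eqref{parequ} with $p<p_S$, every blow-up is of Type I by Giga and Kohn \cite{GK2} and Giga, Matsui and Sasayama \cite{GMS}. For positive solutions this also follows from Quittner's Liouville theorem \cite{Q} and the rescaling method of \cite{PQS2}. A Liouville theorem for \eqref{parsys} below the hyperbola was recently obtained for $n\geq6$ in \cite{Par}.

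On the hyperbola the rescaling method breaks down, because a solution might blow up by shrinking one of the steady states \eqref{bubble}. It has long been expected that positivity forbids this.

\begin{conjecture}
Let $n\geq3$ and $p=p_S$. Every finite time blow-up of a non-negative solution of \eqref{parequ} with bounded initial data is of Type I.
\end{conjecture}

Let us recall what is known about this problem.

For radial solutions the conjecture holds, by Filippas, Herrero and Vel\'azquez \cite{FHV} in the decreasing case and by Matano and Merle \cite{MM1} in general.

For $n\geq7$, Collot, Merle and Rapha\"el \cite{CMR} excluded Type II blow-up near a single bubble. K.~Wang and Wei \cite{WW} then proved the conjecture for $n\geq7$, by a reverse inner-outer gluing argument and a detailed analysis of towers and clusters of bubbles. This is the closest earlier work.

The dimensions $3\leq n\leq6$ behave differently. In each of them Type II blow-up does occur for sign-changing solutions, as predicted in \cite{FHV}. See \cite{dPMWZZ} for $n=3$, \cite{Sc} for $n=4$, \cite{dPMW1} for $n=5$ and \cite{H} for $n=6$. For $n=3$ a positive bubble can even shrink to a point in infinite time \cite{dPMW2}. To our knowledge, the conjecture has remained open in these four dimensions.

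We prove it in all dimensions, and for the system.

\begin{theorem}\label{mainthm}
Let $n\geq3$, $p=q=\frac{n+2}{n-2}$ and $0<T<\infty$. Let $(u,v)$ be a non-negative classical solution of \eqref{parsys} which is bounded on $\mr^n\times(0,T']$ for every $T'<T$. Then there is a constant $C$ such that
\begin{equation}\label{typeI}
\|u(t)\|_\infty+\|v(t)\|_\infty\leq C(T-t)^{-\frac{n-2}4},\qquad 0<t<T.
\end{equation}
Moreover, for every $b\in\mr^n$ the pair $(T-t)^{\frac{n-2}4}(u,v)(b+y\sqrt{T-t},t)$ converges as $t\to T$, locally uniformly in $y$, to $(0,0)$ or to $(\kappa,\kappa)$, where $\kappa=\big(\frac{n-2}4\big)^{\frac{n-2}4}$.
\end{theorem}

\begin{remark}
No symmetry, decay or energy bound is assumed. The sign condition is necessary, by the examples above. In contrast with the subcritical case, no estimate independent of the solution can hold, as the steady states \eqref{bubble} show.
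\end{remark}

\begin{remark}
We do not treat the points of \eqref{hyperbola} with $p\neq q$. There $\alpha\neq\beta$, and we have no substitute for the Giga-Kohn energy of Lemma \ref{GK}.
\end{remark}

We now describe the strategy and the plan of the paper.

The main difficulty is that bubbles may move, cluster and sit on top of one another, while in low dimensions their tails decay slowly. We avoid expanding the solution as a sum of bubbles. The tails of the functions $U_{\lambda,\xi}$ with a fixed center $\xi$ are ordered in $\lambda$. Away from the core of a bubble we can therefore write
\[
u(x,t)=U_{e^{\mu(x,t)},\xi}(x),
\]
even where $u$ is far from that bubble. The function $\mu$ satisfies an equation without zero-order term (Lemma \ref{picone}). Testing it with $e^{-\gamma\mu}$, for a large $\gamma$, gives an entropy which dominates $\lambda^{2-\gamma}$, where $\lambda$ is the size of the bubble. This entropy decreases up to quadratic errors. Any further positive mass, whether from a background or from other bubbles, contributes to its dissipation.

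The favorable sign of positive interactions is familiar from Schoen's blow-up analysis for the Yamabe problem (see \cite{Li}), and it also underlies \cite{WW}. The energy estimates we use are those of Giga and Kohn \cite{GK1,GK2}, and the point selection is the doubling argument of \cite{PQS1,PQS2}. The final comparison of energies is in the spirit of Matano and Merle \cite{MM2}. The new ingredient is the entropy.

Section \ref{sec:pre} contains the Picone-type identity, a linear estimate and the energy estimates. In Section \ref{sec:choice} we choose the scale and the center of each bubble and follow them up to the blow-up time. In Section \ref{sec:entropy} we prove the entropy estimate and Theorem \ref{mainthm}.

\section{Preliminaries and key estimates}\label{sec:pre}

Throughout, $p=\frac{n+2}{n-2}$ and $a=\frac{n-2}2$, so that $a(p-1)=2$ and $a(p+1)=n$. The first lemma combines Trudinger's regularity theorem with the classification quoted above.

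\begin{lemma}[\cite{T}, \cite{CGS}]\label{CGSlemma}
A non-negative weak solution $V\in H^1_\loc(\mr^n)$ of $-\Delta V=V^p$ is either $0$ or one of the functions $U_{\lambda,\xi}$.
\end{lemma}

For $r=|x|$ we write the bubbles centered at the origin as
\[
\Psi(\mu,r):=U_{e^\mu,0}(x)=(n(n-2))^{a/2}\big(2r\cosh(\log r-\mu)\big)^{-a}.
\]
Then $\Psi_\mu=a\Psi\tanh(\log r-\mu)$. Hence $\Psi(\cdot,r)$ increases from $0$ to its maximum on $(-\infty,\log r]$. In the region $\mu\leq\log r-1$ we have, with constants depending only on $n$,
\begin{equation}\label{Psi}
\Psi_\mu\asymp\Psi\asymp e^{a\mu}r^{2-n},\qquad \Psi_{\mu\mu}\leq a\Psi_\mu,\qquad
|\Psi_{\mu\mu}|+r|\Psi_r|+r|\Psi_{\mu r}|\leq C\Psi_\mu .
\end{equation}
We also set
\[
\psi:=\Psi_\mu(0,\cdot)=-(aU+z\cdot\nabla U),\qquad \mathcal L:=\Delta+pU^{p-1}.
\]
Thus $\mathcal L\psi=\mathcal L\partial_kU=0$, and $\psi>0$ for $r>1$.

\begin{lemma}[Picone-type identity]\label{picone}
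Let $u(x)=\Psi(\mu(x),|x|)$, where $\mu$ is a $C^2$ function on an open subset of $\mr^n\setminus\{0\}$. Then
\[
\Psi_\mu\,(\Delta u+u^p)=\operatorname{div}\big(\Psi_\mu^2\nabla\mu\big)-\Psi_\mu\Psi_{\mu\mu}|\nabla\mu|^2,
\]
where the derivatives of $\Psi$ are evaluated at $(\mu(x),|x|)$.
\end{lemma}

\begin{proof}
For fixed $\mu$, the function $\Psi$ solves \eqref{leequ}. Hence
$\Delta u+u^p=\Psi_\mu\Delta\mu+2\Psi_{\mu r}\mu_r+\Psi_{\mu\mu}|\nabla\mu|^2$. Multiply by $\Psi_\mu$.
\end{proof}

Fix $K=e^4$ and a non-decreasing function $\eta(r)$, the square of a smooth function, with $\eta=0$ for $r\leq K$ and $\eta=1$ for $r\geq2K$. We shall use the orthogonality conditions
\begin{equation}\label{orth}
\int(1-\eta)\psi\,\varphi=0,\qquad \int(1-\eta)\partial_kU\,\varphi=0\quad(1\leq k\leq n).
\end{equation}
The next lemma is a form of the well-known non-degeneracy of $U$ (see \cite{R}).

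\begin{lemma}\label{linear}
For every $\varepsilon>0$ and all sufficiently large $R$, every $\varphi\in H^2(B_R)$ satisfying \eqref{orth} obeys
\[
\|\varphi\|^2_{H^1(B_{2K})}\leq\varepsilon\int_{B_R\setminus B_{2K}}\psi^2\Big|\nabla\frac\varphi\psi\Big|^2+R\,\|\mathcal L\varphi\|_{L^2(B_R)}^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $R_j\to\infty$ and counterexamples $\varphi_j$ with $\|\varphi_j\|_{H^1(B_{2K})}=1$. The traces of $\varphi_j$ on $\partial B_{2K}$ are bounded in $L^2$, so $\varphi_j$ is bounded in $H^1_\loc(\mr^n)$. Since $\mathcal L\varphi_j\to0$ in $L^2_\loc$, it is also bounded in $H^2_\loc$. A subsequence converges in $H^1_\loc$ to a function $\varphi\neq0$ which satisfies \eqref{orth},
\[
\mathcal L\varphi=0\quad\text{and}\quad \int_{r>2K}r^{-2}|\nabla_{\mathbb S^{n-1}}\varphi|^2\,\ud z\leq\varepsilon^{-1}.
\]
Let $\phi(r)$ be the coefficient in $\varphi$ of a spherical harmonic of degree $l\geq2$. Then $\int_{2K}^\infty\phi^2r^{n-3}\ud r<\infty$. If $\phi\not\equiv0$, we may assume that $\phi\sim r^l$ at $0$. With $V=-U'>0$,
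\[
\big(r^{n-1}V^2(\phi/V)'\big)'=\big(l(l+n-2)-(n-1)\big)r^{n-3}\phi V .
\]
Hence $\phi$ stays positive and $r^{n-1}V^2(\phi/V)'\geq c>0$ for $r\geq1$. As $V\asymp r^{1-n}$ at infinity, we get $\phi\geq cr$ for large $r$, a contradiction.

So only the degrees $0$ and $1$ occur. In these degrees the radial solutions which are regular at the origin are the multiples of $\psi$ and of $U'$. Thus $\varphi$ is a combination of $\psi$ and the $\partial_kU$, and \eqref{orth} gives $\varphi=0$, again a contradiction.
\end{proof}

We turn to the parabolic problem. From now on the solution in Theorem \ref{mainthm} is denoted by $(u_1,u_2)$, and
\[
u:=\tfrac12(u_1+u_2),\qquad d:=\tfrac12(u_1-u_2).
\]
We discard the zero solution, so that $u>0$. By parabolic regularity, the derivatives of $u$ used below are bounded on $\mr^n\times[t_1,t_2]$ whenever $0<t_1<t_2<T$. The function $d$ solves $d_t-\Delta d+c(x,t)d=0$ with $c\geq0$, so it is bounded on $\mr^n\times(0,T)$. Since $|d|\leq u$,
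\begin{equation}\label{equ}
u_t-\Delta u=u^p+f,\qquad 0\leq f=\frac{(u+d)^p+(u-d)^p}2-u^p\leq Cu^{p-2}d^2 .
\end{equation}
A reader interested only in \eqref{parequ} may take $f=0$. As $p\leq5$, we have $f\leq C(1+u^{\frac{p+1}2})$. For $0<\lambda\leq1$, the rescaled function
\[
\tilde u(z,\theta)=u^{x,t,\lambda}(z,\theta):=\lambda^au(x+\lambda z,t+\lambda^2\theta)
\]
therefore solves $\tilde u_\theta-\Delta\tilde u=\tilde u^p+\tilde f$ with
\begin{equation}\label{ftilde}
0\leq\tilde f\leq C\lambda\big(1+\tilde u^{\frac{p+1}2}\big),\qquad \tilde f\leq C\lambda^{n-2}\tilde u^{p-2}.
\end{equation}

Given a \emph{center} $(b,S)$ with $b\in\mr^n$ and $S\leq T$, we introduce similarity variables by
\[
w(y,s)=\tau^{a/2}u(b+\sqrt\tau\,y,S-\tau),\qquad \tau=e^{-s}.
\]
With $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$,
\begin{equation}\label{weq}
w_s=\rho^{-1}\operatorname{div}(\rho\nabla w)-\tfrac a2w+w^p+\hat f,\qquad
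0\leq\hat f\leq Ce^{-s/2}\big(1+w^{\frac{p+1}2}\big).
\end{equation}
Put $\mathcal E=\frac12|\nabla w|^2+\frac a4w^2-\frac{w^{p+1}}{p+1}$ and
\[
E_0=\int\mathcal E\rho,\quad I=\int w^2\rho,\quad P=\int w^{p+1}\rho,\quad
D=\int\big(w_s^2+|y|^2|\nabla w|^2\big)\rho .
\]
For $f=0$ the following estimates go back to \cite{GK1,GK2}.

\begin{lemma}\label{GK}
There are $s_0$, $C_0$ and $C$ with the following property. For every center with $T-e^{-s_0}\leq S\leq T$, the function $E=E_0+C_0e^{-s}$ is non-increasing on $[s_0,\infty)$, and for $s'\geq s\geq s_0$ and $R\geq1$,
\begin{gather}
I(s)^{\frac{p+1}2}\leq nE(s)\leq C,\label{GK1}\\
\int_{B_R}w(y,s)^2\,\ud y+\int_s^{s+1}\!\!\int_{B_R}\big(w^{p+1}+|\nabla w|^2\big)\leq CR^n,\label{GK2}\\
\Big|\int_s^{s'}\Big(E-\frac Pn\Big)\Big|\leq\frac14|I(s')-I(s)|+Ce^{-s/2},\label{GK3}\\
\int_{s_0}^\infty D\leq C.\label{GK4}
\end{gather}
\end{lemma}

\begin{proof}
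Let $\|\cdot\|$ be the norm of $L^2(\rho\,\ud y)$. Testing \eqref{weq} with $w_s\rho$ and $w\rho$ gives
\begin{equation}\label{twoid}
E_0'\leq-\tfrac12\|w_s\|^2+\tfrac12\|\hat f\|^2,\qquad
\tfrac12I'=-2E_0+\tfrac2nP+\int\hat fw\rho .
\end{equation}
Since $I\leq P^{\frac2{p+1}}$, the second relation implies $P\leq C(1+E_0^++\|w_s\|^2)$. Also $\|\hat f\|^2\leq Ce^{-s}(1+P)$. So, for $s_0$ large and $s\geq s_0$,
\[
E_0'\leq-\tfrac14\|w_s\|^2+Ce^{-s}(1+E_0^+).
\]
The value $E_0(s_0)$ is bounded independently of the center. Hence $E_0\leq C$, and $E'\leq-\frac14\|w_s\|^2$ for a suitable $C_0$.

By \eqref{twoid}, $I'\geq\frac4n(I^{\frac{p+1}2}-nE)$. If the right-hand side were positive at some $s$, then $I$ would become infinite at a finite $s$, because $E$ is non-increasing. This proves \eqref{GK1}. In particular $E\geq0$, and therefore
\begin{equation}\label{GK5}
\int_{s_0}^\infty\|w_s\|^2\leq C,\qquad \int_s^{s+1}\big(P+\|\nabla w\|^2\big)\leq C,\qquad \int_s^{s+1}\|\hat f\|^2\leq Ce^{-s}.
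\end{equation}
These bounds hold for every $b$, so a covering gives \eqref{GK2}. Integrating the second relation in \eqref{twoid} gives \eqref{GK3}.

Finally let $\Theta=n-|y|^2/2$, so that $\operatorname{div}(y\rho)=\Theta\rho$ and $\operatorname{div}(\rho\nabla\Theta)=-\Theta\rho$. Then
\begin{align*}
\int(w_s-\hat f)(y\cdot\nabla w)\rho&=-\|\nabla w\|^2+\int\mathcal E\,\Theta\rho,\\
\int(w_s-\hat f)\,\Theta w\rho&=\int\Big(-|\nabla w|^2-\frac n4w^2+w^{p+1}\Big)\Theta\rho .
\end{align*}
Divide the second line by $p+1$ and add it to the first. Since $p$ is critical, the terms in $w^2$ and $w^{p+1}$ cancel, and
\[
\frac1{2n}\int|y|^2|\nabla w|^2\rho=-\int(w_s-\hat f)\Big(y\cdot\nabla w+\frac{\Theta w}{p+1}\Big)\rho .
\]
By \eqref{GK2}, $\|\Theta w\|$ is bounded. Consequently
\[
\frac1{4n}\int|y|^2|\nabla w|^2\rho\leq n\|w_s-\hat f\|^2+C\|\hat f\|-\frac1{2(p+1)}\frac{\ud}{\ud s}\int\Theta w^2\rho ,
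\]
and \eqref{GK4} follows from \eqref{GK5}.
\end{proof}

We have $u_t=\tau^{-1-a/2}(w_s+\frac12y\cdot\nabla w+\frac a2w)$. Hence for $t=S-\tau$ and any ball $B\subset B_{M\sqrt\tau}(b)$,
\begin{equation}\label{ut}
\int_Bu_t^2\,\ud x\leq C_M\frac{D(s)}\tau+\frac C{\tau^2}\int_Bu^2\,\ud x .
\end{equation}

Call a sequence $(b_j,S_j,s_j)$ \emph{quiet} if $S_j\leq T$, $S_j\to T$, $s_j\to\infty$ and $\int_{s_j-2}^{s_j+2}D_j\to0$. Here the index $j$ refers to the center $(b_j,S_j)$. We write $\tau_j=e^{-s_j}$.

\begin{lemma}\label{compact}
For a quiet sequence, each of the following holds along a subsequence.
\begin{enumerate}
\item[(i)] The functions $w_j(\cdot,s_j+s)$ converge in $L^2_\loc$, uniformly for $|s|\leq2$, to a constant $c\in\{0,\kappa\}$. If they are uniformly bounded on $B_R\times[-\frac12,\frac12]$ for every $R$, then
$\int_{s_j-1/2}^{s_j+1/2}E_j\to c^{p+1}/n$.
\item[(ii)] Let $|x_j-b_j|=O(\sqrt{\tau_j})$, $|\log\frac{S_j-t_j}{\tau_j}|\leq1$ and $\lambda_j=o(\sqrt{\tau_j})$. Then $u^{x_j,t_j,\lambda_j}(\cdot,\theta)$ converges in $L^2_\loc$, locally uniformly in $\theta\in\mr$. The limit does not depend on $\theta$, and it is $0$ or some $U_{\lambda,\xi}$.
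\item[(iii)] Let $|x_j-b_j|=O(\sqrt{\tau_j})$ and $|\log\frac{S_j-t_j}{\tau_j}|\leq\frac12$. Suppose that $u(x_j,t_j)^{-1/a}=o(d_j)$ and $d_j=o(\sqrt{\tau_j})$. Then there are $x_j',t_j',\lambda_j'$ with
\[
\lambda_j'=o(d_j),\qquad |x_j'-x_j|+|t_j'-t_j|^{1/2}\leq2d_j,
\]
such that $u^{x_j',t_j',\lambda_j'}\to U$ locally uniformly in $\mr^n\times\mr$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $B_R\times(s_j-2,s_j+2)$, the function $w_j$ is bounded in $L^{p+1}$, its gradient is bounded in $L^2$, and $\partial_sw_j\to0$ in $L^2$. Rellich's theorem, applied to the time averages, gives the convergence to a limit independent of $s$. The limit is a constant $c$ because $|y|\nabla w_j\to0$ in $L^2_\loc$. Since $w_j^p\to c^p$ in $L^1_\loc$, equation \eqref{weq} gives $c^p=\frac a2c$. The last assertion follows from \eqref{GK3}, because \eqref{GK2} controls the tails of the integrals $I_j$ and $P_j$.

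(ii) Let $\tilde u_j$ be the rescaled function and $Q_R=B_R\times(-R^2,R^2)$. By \eqref{GK2} for the center $(x_j,t_j+2R^2\lambda_j^2)$, the function $\tilde u_j^{p+1}+|\nabla\tilde u_j|^2$ is bounded in $L^1(Q_R)$. By \eqref{ut},
\[
\iint_{Q_R}(\partial_\theta\tilde u_j)^2\leq C\int_{s_j-2}^{s_j+2}D_j+C\frac{\lambda_j^4}{\tau_j^2}\iint_{Q_R}\tilde u_j^2\to0 .
\]
As in (i), $\tilde u_j$ converges to a function $V\in H^1_\loc$ which is independent of $\theta$. By \eqref{ftilde}, $V$ solves \eqref{leequ}, and Lemma \ref{CGSlemma} applies.

(iii) Let $(x_j',t_j')$ maximize $(d_j-|x-x_j|-|t-t_j|^{1/2})_+\,u(x,t)^{1/a}$, and put $\lambda_j'=u(x_j',t_j')^{-1/a}$. The maximum tends to infinity. So the rescaled functions equal $1$ at the origin and are at most $2^a$ on sets which exhaust $\mr^n\times\mr$. By (ii) and parabolic estimates they converge locally uniformly to some $U_{\lambda,\xi}$. Now replace $(x_j',\lambda_j')$ by $(x_j'+\lambda_j'\xi,\lambda\lambda_j')$.
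\end{proof}

\section{Choice of parameters}\label{sec:choice}

In this section the center is $(0,T)$, and $Y\geq1$ is a fixed number on which the constants may depend. We write
\[
\tau=T-t,\qquad g(t)=\tau^{-1}D(-\log\tau).
\]
By \eqref{GK4}, $g$ is integrable up to $T$, and $(0,T,s_j)$ is quiet for every sequence $s_j\to\infty$.

A pair $(\lambda,\xi)\in(0,\infty)\times\mr^n$ is called a \emph{bubble at time $t$} if
\[
m:=\frac{\lambda^2+|\xi|^2}\tau<4Y^2
\]
and the function $\varphi=u^{\xi,t,\lambda}(\cdot,0)-U$ satisfies \eqref{orth} and $\|\varphi\|_{L^2(B_{2K})}<\delta_0$. This weak notion of closeness does not see much smaller bubbles.

To specify $\delta_0$, we differentiate the integrals in \eqref{orth} with respect to $\lambda\partial_\lambda$ and $\lambda\partial_{\xi_k}$. The corresponding derivatives of $\varphi$ are $-\psi+a\varphi+z\cdot\nabla\varphi$ and $\partial_kU+\partial_k\varphi$. After an integration by parts, the Jacobian matrix is
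\begin{equation}\label{jacobian}
\operatorname{diag}\Big(-\int(1-\eta)\psi^2,\int(1-\eta)(\partial_1U)^2,\dots,\int(1-\eta)(\partial_nU)^2\Big)+O\big(\|\varphi\|_{L^2(B_{2K})}\big).
\end{equation}
We take $\delta_0=\delta_0(n)$ so small that:
\begin{enumerate}
\item[(a)] the matrix \eqref{jacobian} has a uniformly bounded inverse when $\|\varphi\|_{L^2(B_{2K})}\leq\delta_0$;
\item[(b)] the distance from $U$ to the constants in $L^2(B_1(z_0))$, for $|z_0|=2$, is at least $2\delta_0$;
\item[(c)] if $\varphi=U_{\lambda,\xi}-U$ satisfies \eqref{orth} and $\|\varphi\|_{L^2(B_{2K})}\leq\delta_0$, then $\varphi=0$.
\end{enumerate}
Property (c) follows from the inverse function theorem, since $U_{\lambda,\xi}\to0$ in $L^2_\loc$ when $(\lambda,\xi)$ leaves all compact subsets of $(0,\infty)\times\mr^n$.

\begin{lemma}\label{gap}
Let $t_j\to T$.
\begin{enumerate}
\item[(i)] If $(\lambda_j,\xi_j)$ is a bubble at time $t_j$, then $\lambda_j^2=o(T-t_j)$, and $u^{\xi_j,t_j,\lambda_j}(\cdot,\theta)\to U$ in $L^2_\loc$, locally uniformly in $\theta$.
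\item[(ii)] Suppose that $u^{x_j,t_j,\ell_j}(\cdot,0)\to U$ in $L^2_\loc$ and $\ell_j^2+|x_j|^2\leq3Y^2(T-t_j)$. Then for large $j$ there is a bubble $(\lambda_j,\xi_j)$ at time $t_j$ with $|\lambda_j-\ell_j|+|\xi_j-x_j|=o(\ell_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\lambda_j^2\geq c(T-t_j)$ along a subsequence, then $U+\varphi_j$ subconverges to a constant by Lemma \ref{compact}(i). This contradicts (b). So Lemma \ref{compact}(ii) applies, and every subsequential limit equals $U$ by (b) and (c).

(ii) This follows from (a) and the implicit function theorem.
\end{proof}

\begin{proposition}\label{curves}
There are $t_0<T$, an integer $N\geq0$ and $C^1$ curves $(\lambda_i(t),\xi_i(t))$ on $(t_0,T)$, $1\leq i\leq N$, which at each time give exactly the bubbles with $m\leq2Y^2$. Along each curve $m\to0$ as $t\to T$. Moreover, for every $R$ and all $t$ close to $T$,
\begin{equation}\label{speed}
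|\dot\lambda_i|^2+|\dot\xi_i|^2+\int_{B_{R\lambda_i}(\xi_i)}u_t^2\,\ud x\leq C_R\,g(t).
\end{equation}
\end{proposition}

\begin{proof}
Let $(\lambda,\xi)$ be a bubble at time $t$. Choose $z_0$ with $|z_0|=2$ and $z_0\cdot\xi=2|\xi|$. On $B_1(z_0)$ we have $|\xi+\lambda z|\geq|\xi|+\lambda$. By (b) and Poincar\'e's inequality, $\int_{B_1(z_0)}|\nabla(U+\varphi)|^2\geq c$. The Dirichlet integral is invariant under our scaling, so $\int|y|^2|\nabla w|^2\rho\geq cm$. That is,
\begin{equation}\label{mbound}
m/\tau\leq Cg .
\end{equation}
By Lemma \ref{gap}(i), $\int_{B_{R\lambda}(\xi)}u^2\leq C_R\lambda^2$ for $t$ close to $T$. Hence \eqref{ut} and \eqref{mbound} give the bound on $u_t$ in \eqref{speed}.

By (a) and the implicit function theorem, the bubbles near $(t,\lambda,\xi)$ form a $C^1$ graph over $t$, and
$|\dot\lambda|+|\dot\xi|\leq C\|u_t\|_{L^2(B_{2K\lambda}(\xi))}$. This gives the rest of \eqref{speed}, and then
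\[
|\dot m|\leq\frac m\tau+2\sqrt{\frac m\tau}\,\big(|\dot\lambda|+|\dot\xi|\big)\leq C_1g .
\]

Choose $t_0$ so that these estimates hold on $(t_0,T)$ with $R=2K$, and so that $C_1\int_{t_0}^Tg\leq Y^2/2$. By Lemma \ref{gap}(i) we may also assume that $\|\varphi\|_{L^2(B_{2K})}\leq\delta_0/2$ for all bubbles after time $t_0$. Before any time $T'<T$ the scale $\lambda$ of a bubble is bounded below, because $u$ is bounded. Therefore every bubble with $m\leq2Y^2$ extends to a curve of bubbles on all of $(t_0,T)$.

Along this curve $m$ has a limit as $t\to T$. The limit is zero by \eqref{mbound}, since $\int\ud t/\tau=\infty$. Hence $m\leq Y^2/2$ on the whole curve. At a fixed time the bubbles with $m\leq2Y^2$ form a compact discrete set, so there are finitely many curves.
\end{proof}

Let $\varphi_i$ be the function $\varphi$ attached to the $i$-th curve. We say that this bubble is \emph{$(R,\delta)$-regular} at time $t$ if $\|\varphi_i\|_{L^\infty(B_R)}\leq\delta$. The next lemma shows that an irregular bubble always carries a much smaller regular one.

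\begin{lemma}\label{tower}
Let $R\geq1$, $\delta>0$ and $0<\varepsilon\leq\frac12$. For all $t$ close to $T$ and every $i$ the following hold.
\begin{enumerate}
\item[(i)] $u(\cdot,t)\geq c_R\lambda_i^{-a}$ on $B_{R\lambda_i}(\xi_i)$, where $c_R>0$ depends only on $n$ and $R$.
\item[(ii)] If the $i$-th bubble is not $(R,\delta)$-regular, then there is an $(R,\delta)$-regular bubble, with index $k$ say, such that $\lambda_k\leq\varepsilon\lambda_i$ and $|\xi_k-\xi_i|\leq2(R+2)\lambda_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde u=u^{\xi_i,t,\lambda_i}$. By the maximum principle $\tilde u(\cdot,0)\geq e^{\Delta}\tilde u(\cdot,-1)$, so (i) follows from Lemma \ref{gap}(i).

For (ii) it suffices to find $k$, regular or not, with $\lambda_k\leq\varepsilon\lambda_i$ and $|\xi_k-\xi_i|\leq(R+2)\lambda_i$. Repeating this step fewer than $N$ times then leads to a regular bubble.

Suppose that the $i$-th bubble is irregular at times $t_j\to T$ at which there is no such $k$, and write $\ell_j=\lambda_i(t_j)$. The functions $\tilde u$ are unbounded on $B_{R+1}\times[-1,0]$. Otherwise Lemma \ref{gap}(i) and parabolic estimates would give $\varphi_i\to0$ uniformly on $B_R$. Passing to a subsequence, we can therefore apply Lemma \ref{compact}(iii) with some $d_j=o(\ell_j)$, and then Lemma \ref{gap}(ii). This yields a bubble of scale $o(\ell_j)$, centered within $(R+1+o(1))\ell_j$ of $\xi_i(t_j)$, at a time $t_j'$ with $|t_j'-t_j|\leq2\ell_j^2$. For this bubble $m\to0$, so it lies on one of the curves, say the $k$-th. By \eqref{speed}, between $t_j'$ and $t_j$ the parameters $\lambda_k$ and $\xi_k$ change by at most
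\[
C\ell_j\Big(\int_{t_j-2\ell_j^2}^Tg\Big)^{1/2}=o(\ell_j).
\]
So $k$ has the required properties at time $t_j$, a contradiction.
\end{proof}

\section{Entropy estimate and proof of the main theorem}\label{sec:entropy}

We keep the setting of Section \ref{sec:choice}. By comparison with the heat equation,
\begin{equation}\label{background}
u\geq c_0>0\qquad\text{on }B_3\times(t_0,T).
\end{equation}

Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $\zeta(r)\in[0,1]$ be the square of a smooth function, with $\zeta=1$ for $r\leq1$ and $\zeta=0$ for $r\geq2$. For $0<u<\Psi(\log r,r)$, define $\mu=\mu(u,r)<\log r$ by $\Psi(\mu,r)=u$. Given $\gamma>n$, put
\begin{align*}
h(u,r)&=e^{-\gamma\mu}\,\Psi_\mu(\mu,r)\,\chi(\log r-\mu),\\
H(u,r)&=\int_\mu^{\log r}e^{-\gamma\mu'}\,\Psi_\mu(\mu',r)^2\,\chi(\log r-\mu')\,\ud\mu',
\end{align*}
and set $h=H=0$ for larger $u$. These functions are smooth and non-negative on $(0,\infty)^2$, and
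\[
\partial_uH=-h,\qquad H(\lambda^{-a}u,\lambda r)=\lambda^{2-n-\gamma}H(u,r).
\]
For $K\leq r\leq2K$ we have $H(U(r),r)\leq C(n)/\gamma$. We can thus fix $\gamma=\gamma(n)>n$ so large that
\[
c_*:=\frac1{\gamma-2}\Big(\int(1-\eta)\psi^2-\int r\eta'(r)H(U,r)\Big)>0 .
\]
The \emph{entropy} of the $i$-th bubble is
\begin{equation}\label{entropy}
F_i(t)=c_*\lambda_i^{2-\gamma}+\int\eta\Big(\frac{|x|}{\lambda_i}\Big)\zeta(|x|)\,H\big(u(\xi_i+x,t),|x|\big)\,\ud x .
\end{equation}
It is a $C^1$ function of $t$.

\begin{proposition}\label{key}
There are positive constants $R,\delta,c,C$ such that the following hold for all $t$ close to $T$ and every $i$.
\begin{enumerate}
\item[(i)] $F_i'\leq CgF_i+C\lambda_i^{-\gamma}$.
\item[(ii)] If the $i$-th bubble is $(R,\delta)$-regular, then $F_i'\leq CgF_i$. If in addition $R\lambda_i\leq\ell\leq1$ and $u(\cdot,t)\geq\Psi(1+\log\lambda_i,\ell)$ on $\partial B_\ell(\xi_i)$, then
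\[
F_i'\leq CgF_i-c\,\lambda_i^{n-2-\gamma}\ell^{2-n}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t$ and drop the index $i$. We may assume that $2K\lambda<1$ and $|\xi|<1$. In this proof $u$, $u_\theta$ and $f$ denote the functions rescaled by $(\xi,t,\lambda)$ and evaluated at $\theta=0$, so that $u=U+\varphi$. We write $z=r\omega$ with $|\omega|=1$, and set
\[
\nu_0=\lambda\dot\lambda,\quad \nu=\lambda\dot\xi,\quad G=\lambda^2g,\quad \tilde F=\lambda^{\gamma-2}F\geq c_*,\quad \tilde\eta=\eta(r)\zeta(\lambda r).
\]
Then $G\tilde F=\lambda^\gamma gF$, and \eqref{speed} becomes
\begin{equation}\label{speed2}
\nu_0^2+|\nu|^2+\|u_\theta\|^2_{L^2(B_R)}\leq C_RG .
\end{equation}
Differentiating \eqref{entropy} and using the definition of $c_*$, we find
\begin{equation}\label{derivative}
\lambda^\gamma F'=-\int\tilde\eta\,h\,\big(\Delta u+u^p+f+\nu\cdot\nabla u\big)+B,
\end{equation}
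where
\[
B=-\nu_0\Big(\int(1-\eta)\psi^2+\int r\eta'\,\big(H(u,r)-H(U,r)\big)\Big).
\]

\medskip
\noindent\textbf{Step 1: an inequality valid for every bubble.}
Let $\mu(z)=\mu(u(z),r)$ and $W=e^{-\gamma\mu}\Psi_\mu^2$. We abbreviate $\chi=\chi(\log r-\mu)$ and $\chi'=\chi'(\log r-\mu)$. An integrand containing one of these two factors is understood to vanish where $\mu$ is undefined, and \eqref{Psi} applies on its support. Put
\[
J=\int\tilde\eta\,W(\chi+\chi')|\nabla\mu|^2,\qquad
\Phi=\int W\chi\,\nabla\mu\cdot\nabla\eta,\qquad
X=\frac12\int\tilde\eta\,W\chi'r^{-2}.
\]
Multiply the identity of Lemma \ref{picone} by $\tilde\eta e^{-\gamma\mu}\chi$ and integrate by parts. Since $\Psi_{\mu\mu}\leq a\Psi_\mu$ and $\gamma-a\geq1$,
\begin{align}
-\int\tilde\eta h(\Delta u+u^p)
&\leq\int W\chi\nabla\mu\cdot\nabla\tilde\eta-\int\tilde\eta W\Big[\big((\gamma-a)\chi+\chi'\big)|\nabla\mu|^2-\chi'\frac{\mu_r}r\Big]\notag\\
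&\leq\int W\chi\nabla\mu\cdot\nabla\tilde\eta-\frac12J+X.\label{main}
\end{align}

On the annulus $1\leq\lambda r\leq2$, \eqref{background} gives $u\geq c_0r^{-a}$. There $\mu\geq\log r-C$, and so $W\leq Cr^{2-n-\gamma}$. As $(\zeta')^2\leq C\zeta$, Young's inequality yields
\begin{equation}\label{outer}
\int W\chi\nabla\mu\cdot\nabla\tilde\eta\leq\Phi+\frac18J+C\lambda^\gamma .
\end{equation}

For the term with $\nu$ we have $h\nabla u=W\chi\nabla\mu+h\Psi_r\,\omega$. Every $C^1$ function $k$ on $\mathbb S^{n-1}$ satisfies
\[
\int_{\mathbb S^{n-1}}k\;\nu\cdot\omega=\frac1{n-1}\int_{\mathbb S^{n-1}}\nu\cdot\nabla_{\mathbb S^{n-1}}k .
\]
We apply this on each sphere to $k=h\Psi_r$, which depends on $\omega$ only through $\mu$. By \eqref{Psi}, $|\nabla_{\mathbb S^{n-1}}k|\leq CW(\chi+\chi')|\nabla\mu|$. Hence
\[
\Big|\int\tilde\eta\,h\,\nu\cdot\nabla u\Big|\leq C|\nu|\int\tilde\eta W(\chi+\chi')|\nabla\mu|
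\leq\frac18J+C|\nu|^2\int\tilde\eta W(\chi+\chi').
\]
If $\mu\leq\log r-3$, then $W\leq CH$, as one sees by restricting the integral defining $H$ to $[\mu,\mu+1]$. Otherwise $W\leq Cr^{2-n-\gamma}$, which is integrable over $\{r\geq K\}$. So the last integral is at most $C\tilde F$.

Since $hf\geq0$, we conclude from \eqref{speed2}--\eqref{outer} that
\begin{equation}\label{general}
\lambda^\gamma F'\leq-\frac14J+\Phi+X+B+CG\tilde F+C\lambda^\gamma .
\end{equation}
Where $\chi'\neq0$ we have $\mu\geq\log r-2$, and therefore
\begin{equation}\label{X}
X\leq C(n)\int_{\{r\geq K,\ \chi'\neq0\}}r^{-\gamma-n}\,\ud z .
\end{equation}

\medskip
\noindent\textbf{Step 2: proof of (i).}
By Lemma \ref{tower}(i), $u\geq c$ on $B_{2K}$. So $W\chi$ and $H$ are bounded on the support of $\eta'$. It follows that $\Phi\leq\frac18J+C$ and $|B|\leq C|\nu_0|\leq C+CG$. Also $X\leq C$ by \eqref{X}. Now (i) follows from \eqref{general}.

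\medskip
From now on the bubble is $(R,\delta)$-regular with $R>2K$. We shall first fix $R$ large and then $\delta$ small. In particular we require that $|\varphi|\leq U/2$ on $B_R$, and that $|\mu|\leq\frac12$ for $K\leq r\leq R$. Then $\chi=1$ on this annulus.

\medskip
\noindent\textbf{Step 3: the dissipation along rays.}
For each direction $\omega$, let $\varrho(\omega)$ be the first radius $r\geq R$ at which $u(r\omega)=\Psi(1,r)$. We have $\Psi(1,r)\leq Cr^{2-n}$, while $u\geq c_0\lambda^a$ for $r\leq1/\lambda$. Hence, for $t$ close to $T$,
\begin{equation}\label{rho}
R<\varrho(\omega)\leq C\lambda^{-1/2}\leq1/\lambda .
\end{equation}
On some segment $[r_1,\varrho]$ of the ray, with $r_1\geq R$, the function $\mu$ goes from $\frac12$ to $1$ and stays between these values. There $\tilde\eta=\chi=1$ and $W\geq cr^{4-2n}$. By the Cauchy-Schwarz inequality,
\[
\int_{r_1}^{\varrho}r^{3-n}\mu_r^2\,\ud r\geq\frac14\Big(\int_0^\varrho r^{n-3}\,\ud r\Big)^{-1}=\frac{n-2}4\,\varrho^{2-n}.
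\]
Integrating in $\omega$ and using \eqref{rho}, we obtain
\begin{equation}\label{ray}
J\geq c(n)\int_{\mathbb S^{n-1}}\varrho^{2-n}\,\ud\omega\geq c\lambda^a .
\end{equation}
For $K\leq r<\varrho(\omega)$ we have $\mu<1$, so $\chi'=0$. Thus \eqref{X} and \eqref{ray} give
\begin{equation}\label{X2}
X\leq C(n)\int_{\mathbb S^{n-1}}\varrho^{-\gamma}\,\ud\omega\leq C_2R^{n-2-\gamma}J,\qquad C_2=C_2(n).
\end{equation}

\medskip
\noindent\textbf{Step 4: cancellation of the linear terms.}
Let $A=\|\varphi\|^2_{H^1(B_{2K})}$. The constants which multiply $A$ in this step depend only on $n$. The time derivative of the first condition in \eqref{orth} reads
\[
\int(1-\eta)\psi\,\big[u_\theta+\nu_0(au+z\cdot\nabla u)+\nu\cdot\nabla u\big]=0 .
\]
Insert $u=U+\varphi$, and recall that $aU+z\cdot\nabla U=-\psi$ and $\int(1-\eta)\psi\nabla U=0$. As $H(u,r)-H(U,r)=O(|\varphi|)$ on the support of $\eta'$, we get
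\[
B=-\int(1-\eta)\psi\,u_\theta+O\big((|\nu_0|+|\nu|)\sqrt A\big).
\]
On $B_{2K}$ we have $u_\theta=\mathcal L\varphi+O(\varphi^2)+f$, and $f\leq C\lambda^{n-2}$ by \eqref{ftilde}. Moreover $\psi\mathcal L\varphi=\operatorname{div}(\psi\nabla\varphi-\varphi\nabla\psi)$. Therefore
\[
B\leq-\int\psi^2\,\nabla\frac\varphi\psi\cdot\nabla\eta+C(n)A+CG+C\lambda^{n-2}.
\]
For $K\leq r\leq R$ we have $\varphi=\Psi(\mu,r)-\Psi(0,r)$, and so
\begin{equation}\label{taylor}
\frac\varphi\psi=\mu+\mu^2k_1(\mu,r),\qquad W=\psi^2\big(1+\mu\,k_2(\mu,r)\big),
\end{equation}
with smooth functions $k_1$ and $k_2$. On the support of $\eta'$ this gives
\[
\Big|W\nabla\mu-\psi^2\nabla\frac\varphi\psi\Big|\leq C(n)\big(\mu^2+|\nabla\mu|^2\big)\leq C(n)\big(\varphi^2+|\nabla\varphi|^2\big).
\]
So the linear parts of $\Phi$ and $B$ cancel, and
\begin{equation}\label{cancel}
\Phi+B\leq C_3A+CG+C\lambda^{n-2},\qquad C_3=C_3(n).
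\end{equation}

\medskip
\noindent\textbf{Step 5: proof of (ii).}
Let $\varepsilon=1/(128C_3)$. Fix $R$ so large that Lemma \ref{linear} holds with this $\varepsilon$ and that $C_2R^{n-2-\gamma}\leq\frac1{16}$. Put
\[
Q=\int_{B_R\setminus B_{2K}}\psi^2\Big|\nabla\frac\varphi\psi\Big|^2 .
\]
By the trace and Poincar\'e inequalities, $\|\varphi\|_{L^2(B_R)}^2\leq C_R(A+Q)$. For small $\delta$, \eqref{taylor} therefore gives
\[
Q\leq2J+C_R\delta^2(A+Q).
\]
The equation for $u$, together with \eqref{ftilde} and \eqref{speed2}, gives
\[
\|\mathcal L\varphi\|^2_{L^2(B_R)}\leq C_R\big(G+\lambda^{n-2}+\delta^2(A+Q)\big).
\]
By Lemma \ref{linear},
\[
A+\varepsilon Q\leq2\varepsilon Q+R\|\mathcal L\varphi\|^2_{L^2(B_R)}
\leq4\varepsilon J+C_R(G+\lambda^{n-2})+C_R\delta^2(A+Q).
\]
We fix $\delta$ so small that the last term is at most $\frac12(A+\varepsilon Q)$. Then $C_3A\leq\frac1{16}J+C(G+\lambda^{n-2})$. Inserting this, \eqref{X2} and \eqref{cancel} into \eqref{general}, we arrive at
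\[
\lambda^\gamma F'\leq-\frac18J+CG\tilde F+C\lambda^{n-2}.
\]
Since $\lambda^{n-2}=\lambda^{2a}$ and $\lambda\to0$, \eqref{ray} shows that the last term is at most $\frac1{16}J$ for $t$ close to $T$. Hence
\[
F'\leq CgF-\tfrac1{16}\lambda^{-\gamma}J .
\]
Under the additional hypothesis in (ii), $\varrho(\omega)\leq\ell/\lambda$ for every $\omega$. Then $J\geq c(\lambda/\ell)^{n-2}$ by \eqref{ray}, which completes the proof.
\end{proof}

\begin{proposition}\label{nobubble}
For every $b\in\mr^n$ and every $Y\geq1$, the function $w$ with center $(b,T)$ is bounded on $B_Y\times[s_0,\infty)$. As $s\to\infty$ it converges locally uniformly to $0$ or to $\kappa$, and
\begin{equation}\label{limitenergy}
\lim_{s\to\infty}E_0(s)\leq\frac{\kappa^{p+1}}n .
\end{equation}
\end{proposition}

\begin{proof}
We may take $b=0$. If $w$ is unbounded on $B_Y\times[s_0,\infty)$, then Lemma \ref{compact}(iii) and Lemma \ref{gap}(ii) produce bubbles with $m\leq2Y^2$ at times tending to $T$. So $N\geq1$ in Proposition \ref{curves}.

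Take $R$ and $\delta$ from Proposition \ref{key}, and let $t$ be close to $T$. Suppose that the $i$-th bubble is not regular at time $t$. Let $k$ be the regular bubble given by Lemma \ref{tower}(ii), for a small $\varepsilon\leq1/R$. By Lemma \ref{tower}(i), $u\geq c_{2R+6}\lambda_i^{-a}$ on $\partial B_{\lambda_i}(\xi_k)$. On the other hand,
\[
\Psi(1+\log\lambda_k,\lambda_i)\leq C\lambda_k^a\lambda_i^{-2a}\leq C\varepsilon^a\lambda_i^{-a}.
\]
For small $\varepsilon$, Proposition \ref{key}(ii) thus applies to $k$ with $\ell=\lambda_i$, and gives
\[
F_k'\leq CgF_k-c\,\varepsilon^{n-2-\gamma}\lambda_i^{-\gamma}.
\]
The constants here do not depend on $\varepsilon$, and each $k$ serves at most $N$ indices $i$. Since $\gamma>n-2$, we can fix $\varepsilon$ so small that these negative terms absorb the terms $C\lambda_i^{-\gamma}$ of all irregular bubbles in Proposition \ref{key}(i). Summing over all bubbles, we obtain
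\[
\frac{\ud}{\ud t}\sum_{i=1}^NF_i\leq Cg\sum_{i=1}^NF_i\qquad\text{for all $t$ close to $T$.}
\]
As $g$ is integrable, the sum stays bounded. This contradicts $F_1\geq c_*\lambda_1^{2-\gamma}\to\infty$.

So $w$ is locally bounded, uniformly in $s$. By Lemma \ref{compact}(i) and parabolic estimates, its limit points as $s\to\infty$ are among the constants $0$ and $\kappa$. By continuity in $s$ there is only one. Finally, \eqref{limitenergy} follows from Lemma \ref{compact}(i) and the monotonicity of $E$.
\end{proof}

It remains to make the bound uniform in $b$. For this we use the fact that a bubble has more energy than the constant $\kappa$. Set
\[
E_*:=\frac1n(4\pi)^{-n/2}\int U^{p+1}=\frac1n\Big(\frac{n(n-2)}4\Big)^{n/2}\frac{\Gamma(n/2)}{\Gamma(n)} .
\]
Since $\Gamma'(x)/\Gamma(x)<\log x$, we have $\Gamma(n)/\Gamma(n/2)<n^{n/2}$. Therefore
\begin{equation}\label{energygap}
E_*>\frac1n\Big(\frac{n-2}4\Big)^{n/2}=\frac{\kappa^{p+1}}n .
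\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The convergence statement follows from Proposition \ref{nobubble}, because $u_1-u_2$ is bounded.

Suppose that \eqref{typeI} fails. Then there are points $(x_j,t_j)$ with $t_j\to T$ such that, for $\lambda_j=u(x_j,t_j)^{-1/a}$,
\[
u\leq2u(x_j,t_j)\ \text{ on }\mr^n\times(0,t_j],\qquad \lambda_j^2=o(T-t_j).
\]
Consider the centers $(x_j,S_j)$ with $S_j=t_j+\lambda_j^2$. At $s=-2\log\lambda_j$ we have $w_j(0)=1$, and $|\nabla w_j|\leq C$ by parabolic estimates. By \eqref{GK1} and monotonicity,
\begin{equation}\label{lower}
E_j(s)\geq c_1>0\qquad\text{for }s_0\leq s\leq-2\log\lambda_j .
\end{equation}
The length of the interval $(-\log(T-t_j),-2\log\lambda_j)$ tends to infinity. By \eqref{GK4} we can choose $s_j$ in its middle third so that $(x_j,S_j,s_j)$ is quiet. Then $\tau_j=o(T-S_j)$.

Let $c$ be the constant given by Lemma \ref{compact}(i). For any $L>1$ and large $j$ we have $S_j+(L-1)\tau_j\leq T$. At time $S_j-\tau_j$, the function $w$ with center $(x_j,S_j+(L-1)\tau_j)$ equals $L^{a/2}w_j(\sqrt L\,y,s_j)$. Hence \eqref{GK1} gives $L^ac^2\leq C$ for every $L$, so $c=0$.

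In view of \eqref{lower} and Lemma \ref{compact}(i), the functions $w_j(y,s_j+s)$ are unbounded on some set $B_R\times[-\frac12,\frac12]$. Lemma \ref{compact}(iii) now gives $x_j'$, $t_j'\to T$ and $\lambda_j'\to0$ such that $\tilde u_j=u^{x_j',t_j',\lambda_j'}\to U$ locally uniformly in $\mr^n\times\mr$.

Let $E^j$ and $P^j$ refer to the center $(x_j',t_j')$. At $s=-2\log\lambda_j'-\sigma$,
\[
P^j=(4\pi)^{-n/2}\int\tilde u_j(z,-e^\sigma)^{p+1}\exp\big(-e^{-\sigma}|z|^2/4\big)\,\ud z .
\]
We average over $0\leq\sigma\leq M$ and use \eqref{GK3}, \eqref{GK1}, Fatou's lemma and the monotonicity of $E^j$. For every fixed $s\geq s_0$ this gives
\[
\liminf_{j\to\infty}E^j(s)\geq\frac{(4\pi)^{-n/2}}{nM}\int_0^M\!\!\int U^{p+1}\exp\big(-e^{-\sigma}|z|^2/4\big)\,\ud z\,\ud\sigma-\frac CM .
\]
Letting $M\to\infty$, we get $\liminf_jE^j(s)\geq E_*$.

Finally, a subsequence of the translates $(u_1,u_2)(x_j'+\cdot,\cdot)$ converges in $C^{2,1}_\loc(\mr^n\times(0,T))$ to a solution which again satisfies the hypotheses of Theorem \ref{mainthm}. Let $\bar E_0$ be its energy with center $(0,T)$. By dominated convergence,
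\[
\bar E_0(s)+C_0e^{-s}\geq E_*\qquad\text{for every }s\geq s_0 .
\]
In particular the limit solution is not zero, and Proposition \ref{nobubble} applies to it. Letting $s\to\infty$ and using \eqref{limitenergy}, we obtain $E_*\leq\kappa^{p+1}/n$. This contradicts \eqref{energygap}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017), 215--285.

\bibitem{dPMW1} M. del Pino, M. Musso and J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, Acta Math. Sin. (Engl. Ser.) 35 (2019), 1027--1042.

\bibitem{dPMW2} M. del Pino, M. Musso and J. Wei, Infinite-time blow-up for the 3-dimensional energy-critical heat equation, Anal. PDE 13 (2020), 215--274.

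\bibitem{dPMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang and Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.

\bibitem{FHV} S. Filippas, M. A. Herrero and J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000), 2957--2982.

\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GK1} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{GK2} Y. Giga and R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{GMS} Y. Giga, S. Matsui and S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004), 483--514.

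\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng and T. Yuan, Classification of positive solutions to the critical Lane-Emden system, arXiv:2610.27875.

\bibitem{H} J. Harada, A type II blowup for the six dimensional energy critical heat equation, Ann. PDE 6 (2020), Paper No. 13.

\bibitem{LLW} K. Li, M. Li and J. Wei, On a new region for the Lane-Emden conjecture in higher dimensions, arXiv:2510.06613.

\bibitem{Li} Y. Y. Li, Prescribing scalar curvature on $S^n$ and related problems, Part I, J. Differential Equations 120 (1995), 319--410.

\bibitem{MM1} H. Matano and F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004), 1494--1541.

\bibitem{MM2} H. Matano and F. Merle, Classification of type I and type II behaviors for a supercritical nonlinear heat equation, J. Funct. Anal. 256 (2009), 992--1064.

\bibitem{Mi} E. Mitidieri, The Lane-Emden conjecture via the Rellich identity and De Giorgi-Stampacchia truncations, arXiv:2612.18920.

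\bibitem{OA} OpenAI, The subcritical H\'enon-Lane-Emden conjecture, preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{Par} \emph{The parabolic Lane-Emden conjecture for $n\geq6$}, preprint, arXiv:2612.25960.

\bibitem{PQS1} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. I. Elliptic equations and systems, Duke Math. J. 139 (2007), 555--579.

\bibitem{PQS2} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. II. Parabolic equations, Indiana Univ. Math. J. 56 (2007), 879--908.

\bibitem{Q} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{R} O. Rey, The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent, J. Funct. Anal. 89 (1990), 1--52.

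\bibitem{Sc} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012), 3922--3983.

\bibitem{S} Ph. Souplet, The proof of the Lane-Emden conjecture in four space dimensions, Adv. Math. 221 (2009), 1409--1427.

\bibitem{T} N. S. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds, Ann. Scuola Norm. Sup. Pisa (3) 22 (1968), 265--274.

\bibitem{WW} K. Wang and J. Wei, Nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.

\end{thebibliography}

\end{document}
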